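# Local limit theorems for critical percolation clusters in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, on a transitive graph with mean-field critical behaviour, the critical bond percolation cluster of a fixed vertex has exactly $n$ vertices with probability of order $n^{-3/2}$. This covers $\mathbb Z^d$ for $d\ge 11$ and sufficiently spread-out lattices for every $d>6$, and for the latter we obtain exact asymptotics. We also show that a super-Brownian limit for clusters of size at least $n$ implies convergence to integrated super-Brownian excursion for clusters of size exactly $n$. The proofs combine Landau–Kolmogorov inequalities with Bernoulli sums embedded in the cluster at every scale.

## 1. Introduction

In high dimensions, the critical percolation cluster of the origin has at least $n$ vertices with probability of order $n^{-1/2}$. Does it have exactly $n$ vertices with probability of order $n^{-3/2}$? The second statement is the traditional meaning of the exponent value $\delta=2$ (Grimmett [10], Section 9.1), but the first is what is usually proved. It follows from the triangle condition by the work of Barsky and Aizenman [2].

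The only pointwise result that we know for high-dimensional lattices is due to Hara and Slade [14]. Using a lace expansion with a complex magnetic field, they obtained the asymptotics $cn^{-3/2}$ for the nearest-neighbour model in sufficiently large dimension. Their theorem does not reach $d=11$, and it does not cover spread-out models down to the critical dimension six. The recent limit theorems of Blanc-Renaudie and Hutchcroft [6] and of Cabezas, Croydon, Fribergh and Kawamoto [8] describe the large-scale shape of the cluster, but weak convergence alone does not control point probabilities.

We follow the principle of Röllin and Ross [21]: a weak limit theorem becomes a local one, by interpolation, once higher differences of the distribution are bounded. Let $K$ be the vertex set of the critical cluster of a fixed vertex, and write
$$u(n)=\mathbb P(|K|=n),\qquad \Delta f(n)=f(n+1)-f(n).$$
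A simple case of Theorem 2.2 below is that, under the triangle condition on $\mathbb Z^d$,
$$u(n)\asymp n^{-3/2}\qquad\text{and}\qquad \Delta^k u(n)=O(n^{-3/2-k})\quad\text{for every }k. \tag{1.1}$$

### Percolation on a tree

On the rooted tree in which every vertex has $j\ge2$ children, the critical probability is $p=1/j$, and the hitting time theorem gives
$$u(n)=\frac1n\,\mathbb P\big(\mathrm{Bi}(jn,p)=n-1\big)\sim\frac{n^{-3/2}}{\sqrt{2\pi(1-p)}}.$$
Suppose that this formula were not available. A cluster of size about $n$ has order $n$ leaves, and attaching or detaching single vertices embeds a binomial variable in $|K|$. This smooths the distribution only over distances of order $\sqrt n$, whereas (1.1) requires order $n$.

However, the cluster also has order $n/s$ disjoint branches of size about $s$, and these smooth it at frequencies of order $1/s$. Our main task is to find such branches on a graph with cycles, outside an event whose probability is exponentially small in $n/s$.

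Section 2 states the main theorem and carries out the interpolation. Section 3 contains the smoothing estimates, and Section 4 applies them to specific models.

## 2. Main result

We need a discrete Landau–Kolmogorov inequality on a half-line; see Kwong and Zettl [19] for the general theory.

**Lemma 2.1.** *Let $f$ be bounded on $\{n,n+1,\dots\}$ and put $M_k=\sup_{j\ge n}|\Delta^kf(j)|$. For $0<k<l$,*
$$M_k\le 2^{k(l-k)}M_0^{1-k/l}M_l^{k/l}.$$

*Proof.* For integers $h\ge1$ we have $|f(j+h)-f(j)-h\Delta f(j)|\le h(h-1)M_2/2$. Hence $M_1\le 2M_0/h+(h-1)M_2/2$, and optimizing over $h$ gives $M_1^2\le4M_0M_2$. Applied to the differences of $f$, this shows that the sequence $2^{k^2}M_k$ is log-convex. ∎

Let $G=(V,E)$ be an infinite connected vertex-transitive graph of finite degree $b$, with a root $o$. Under $\mathbb P_q$, edges are open independently with probability $q$, and $K$ is the vertex set of the open cluster of $o$. Put $p=p_c$ and $\mathbb P=\mathbb P_p$. We call $G$ *mean-field* if, for some $A\ge1$,
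$$A^{-1}x^{-1/2}\le \mathbb P(|K|\ge x)\le Ax^{-1/2}\qquad(x\ge1), \tag{2.1}$$
$$\mathbb E_q|K|\le \frac{A}{p-q}\qquad(q<p). \tag{2.2}$$
In this case $0<p<1$ and $K$ is almost surely finite. For $r\ge0$ and $f:V^r\to[-1,1]$, define
$$W_f=\sum_{x\in K^r}f(x),\qquad u_f(n)=\mathbb E\{W_f;\,|K|=n\}.$$
The choice $r=0$, $f=1$ gives $u_f=u$.

**Theorem 2.2.** *Let $G$ be mean-field.*

*(i) For all $k,r\ge0$ there is $C$ such that, for all $f:V^r\to[-1,1]$ and $n\ge1$,*
$$|\Delta^ku_f(n)|\le Cn^{r-3/2-k}.$$

*(ii) There is $c>0$ such that $u(n)\ge cn^{-3/2}$ for all $n\ge1$.*

The proof occupies Section 3. To state the consequences, let $\mu_n^r$ be the joint law of $r$ points sampled uniformly with replacement from $K$, under $\mathbb P(\,\cdot\mid|K|=n)$.

**Corollary 2.3.** *Let $G$ be mean-field.*

*(i) We have $u(n)\asymp n^{-3/2}$ and $u(n+1)/u(n)=1+O(1/n)$.*

*(ii) If $\mathbb P(|K|\ge n)\sim an^{-1/2}$, then*
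$$u(n)\sim \frac a2\,n^{-3/2},\qquad \frac{u(n+1)}{u(n)}=1-\frac3{2n}+o(1/n).$$

*(iii) For every $r$, we have $d_{\mathrm{TV}}(\mu_n^r,\mu_{n+1}^r)=O(1/n)$.*

*Proof.* Part (i) is immediate. For (ii), let $F(n)=\mathbb P(|K|\ge n)-an^{-1/2}$. Then $F(n)=o(n^{-1/2})$, and $\Delta^3F(n)=O(n^{-7/2})$ by Theorem 2.2. Lemma 2.1 gives $\Delta F(n)=o(n^{-3/2})$ and $\Delta^2F(n)=o(n^{-5/2})$, which yield the two claims.

For (iii), write $\int f\,d\mu_n^r=u_f(n)/(n^ru(n))$. Uniformly in $f$, numerator and denominator are $O(n^{r-3/2})$ and their differences are $O(n^{r-5/2})$. The denominator is at least $cn^{r-3/2}$. ∎

**Remarks.**

1. If the error in the tail asymptotics is $O(n^{-1/2-\eta})$, then Lemma 2.1 with large $l$ gives an error $O(n^{-3/2-\eta'})$ for $u(n)$, for every $\eta'<\eta$. We do not prove that the constant $a$ exists on every mean-field graph.

2. Convergence of $u(n+1)/u(n)$ on $\mathbb Z^d$ follows from the pattern theorem of Madras [20], which uses modifications of bounded size.

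3. Embedded sums of independent variables are a standard source of smoothness; see [21], Section 4.4, and the references there. Járai [18] and van den Berg and Conijn [3] found such sums in planar critical clusters by conditioning on open circuits. Bollobás, Fill and Riordan [7] smoothed at successive scales in their analysis of Quicksort. Building critical clusters from slightly subcritical ones is also an established idea; see, for example, Bhamidi, Broutin, Sen and Wang [5].

## 3. Estimating the smoothness of the cluster size

Throughout this section $G$ is mean-field, and $c,C$ are positive constants that may change from line to line. Integrating (2.1) gives
$$\mathbb E(|K|\wedge x)\le 2A\sqrt x. \tag{3.1}$$
Both parts of Theorem 2.2 rest on the following decomposition, whose proof is deferred to Section 3.3.

**Theorem 3.1.** *There are constants $s_0,\Lambda\ge1$ and $c,C>0$ with the following property. For every real $s\ge s_0$ there are, on an extended probability space, a $\sigma$-algebra $\mathcal F$ and disjoint finite $\mathcal F$-measurable sets $K_0,D_1,\dots,D_N$, with $N$ also $\mathcal F$-measurable, such that*
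$$K=K_0\cup\bigcup_{i:\,\xi_i=1}D_i,\qquad s\le|D_i|\le\Lambda s.$$
*Given $\mathcal F$, the $\xi_i$ are independent $\mathrm{Be}(p)$ variables. For all real $n\ge s$,*
$$\mathbb P\big(|K|\ge n,\ N<cn/s\big)\le Cs^{-1/2}e^{-cn/s}. \tag{3.2}$$
*The same holds for $s=1$, with $|D_i|=1$ for all $i$.*

Since $\xi_1=1$ forces $|K|\ge s$, any such decomposition satisfies
$$\mathbb P(N\ge1)\le p^{-1}As^{-1/2}. \tag{3.3}$$

### 3.1. Bounds on differences

**Lemma 3.2.** *Fix integers $r\ge0$ and $\ell\ge1$, and let $g(x)=e^{-x}(1-e^{-x})^\ell$. Uniformly in $f:V^r\to[-1,1]$, $n\ge1$ and $|\theta|\le\pi$,*
$$\big|\mathbb E\{W_f\,g(|K|/n)e^{\mathrm i\theta|K|}\}\big|\le Cn^{r-1/2}(1+n|\theta|)^{-(\ell-1)/2}.$$

*Proof.* We have
$$|W_f|\,g(|K|/n)\le Cn^r\big(1\wedge |K|/n\big)^\ell. \tag{3.4}$$
Together with (3.1), this settles the case $n|\theta|\le1$.

Suppose that $n|\theta|>1$. Apply Theorem 3.1 with $s=1/(\Lambda|\theta|)$ if this number is at least $s_0$, and with $s=1$ otherwise. In both cases $s\le n$ and $n/s\ge n|\theta|/\pi$, and each $\theta|D_i|$ is at distance at least $1/(\Lambda s_0)$ from $2\pi\mathbb Z$. So there is a constant $\vartheta\in(0,1)$ such that
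$$\big|1-p+pze^{\mathrm i\theta|D_i|}\big|\le\vartheta\qquad(0\le z\le1).$$
Put $n_0=\sqrt{ns}$ and $N_0=cn_0/s$, with $c$ as in (3.2).

First consider the event $\{N\ge N_0\}\in\mathcal F$. The function $g$ is a linear combination of $e^{-hx}$ for $h=1,\dots,\ell+1$. Given $\mathcal F$, the variable $W_f$ is a sum of at most $(|K_0|+\Lambda sN)^r$ terms. Each term is a coefficient in $[-1,1]$ times a product of at most $r$ of the $\xi_i$. By conditional independence,
$$\big|\mathbb E\{W_fe^{(\mathrm i\theta-h/n)|K|}\mid\mathcal F\}\big|\le(|K_0|+\Lambda sN)^re^{-|K_0|/n}\vartheta^{N-r}\le Cn^r\vartheta^{N/2}.$$
By (3.3), this event contributes at most $Cn^rs^{-1/2}\vartheta^{N_0/2}$.

By (3.4), (3.1) and (3.2), the event $\{N<N_0\}$ contributes at most
$$Cn^r\Big(\mathbb E\{(|K|/n)^\ell;|K|<n_0\}+\mathbb P(|K|\ge n_0,N<N_0)\Big)\le Cn^r\Big(n^{-1/2}(n_0/n)^{\ell-1}+s^{-1/2}e^{-cn_0/s}\Big).$$
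Since $n/n_0=n_0/s=(n/s)^{1/2}$, both contributions are at most $Cn^{r-1/2}(n/s)^{-(\ell-1)/2}$. ∎

*Proof of Theorem 2.2(i).* Take $\ell=2k+5$. Let $v(j)=g(j/n)u_f(j)$ for $j\ge1$, and $v(j)=0$ otherwise. Fourier inversion and Lemma 3.2 give, for $0\le i\le k$,
$$\|\Delta^iv\|_\infty\le Cn^{r-1/2}\int_{-\pi}^{\pi}|\theta|^i(1+n|\theta|)^{-k-2}\,d\theta\le Cn^{r-3/2-i}.$$
The function $1/g$ is smooth on $(0,\infty)$, so the $i$th difference of $j\mapsto1/g(j/n)$ is $O(n^{-i})$ for $n\le j\le n+k$. Now apply the Leibniz rule for differences to $u_f(j)=v(j)/g(j/n)$ at $j=n$. ∎

### 3.2. The lower bound

We pass mass from long intervals to successively shorter ones, using the following comparison.

**Lemma 3.3.** *Let $S=w_0+\sum_{i=1}^Nw_i\xi_i$, where the $\xi_i$ are independent $\mathrm{Be}(p)$ variables and the $w_i$ are constants with $s\le w_i\le\Lambda s$ for $i\ge1$. There are $\Lambda'\ge1$ and $N_*,z_*>0$, depending only on $p$ and $\Lambda$, such that the following holds. If $N\ge N_*$, $0\le z\le z_*$ and $|x-\mathbb ES|\le zNs$, then for all $H>0$,*
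$$\mathbb P(|S-x|\le\Lambda's)\ge cN^{-1/2}e^{-CzH/s}\,\mathbb P(|S-x|\le H).$$

*Proof.* For $|\lambda|\le1/s$, let $\mathbb Q_\lambda$ have density $e^{\lambda(S-x)}/Z_\lambda$. Under $\mathbb Q_\lambda$ the $\xi_i$ are independent, with means bounded away from $0$ and $1$. Thus $S$ has variance of order $Ns^2$.

This variance is the derivative in $\lambda$ of the mean of $S$. For small $z_*$ we can therefore find $|\lambda|\le Cz/s\le1/s$ for which the mean is $x$. The Berry–Esseen theorem, whose error here is $O(N^{-1/2})$, gives $\mathbb Q_\lambda(|S-x|\le\Lambda's)\ge N^{-1/2}$ if first $\Lambda'$ and then $N_*$ are chosen large. Hence
$$\mathbb P(|S-x|\le\Lambda's)\ge Z_\lambda e^{-\Lambda'}N^{-1/2},\qquad \mathbb P(|S-x|\le H)\le Z_\lambda e^{|\lambda|H}.\qquad∎$$

**Lemma 3.4.** *There is $c_0>0$ such that, for every $\delta>0$, there is $\delta'>0$ with the following property for all sufficiently large integers $n$:*
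$$\mathbb P\big(n\le|K|\le(1+c_0)n\big)\ge\delta n^{-1/2}\quad\text{implies}\quad u(n)\ge\delta'n^{-3/2}.$$

*Proof.* Apply Theorem 3.1 at a scale $s\in[s_0,n/2]$, and put $\mu=\mathbb E(|K|\mid\mathcal F)$. For $1\le y\le(n/s)^{1/2}$, let $\mathcal R$ be the event that
$$\frac{c_1n}s\le N\le\frac{4n}{ps},\qquad \sum_i\xi_i\ge\frac{pN}2,\qquad \big||K|-\mu\big|\le ys\sqrt N.$$
For a suitable constant $c_1\in(0,1)$,
$$\mathbb P\big(n/2\le|K|\le2n,\ \mathcal R^c\big)\le Cs^{-1/2}e^{-cy^2}. \tag{3.5}$$
Indeed, (3.2) handles the lower bound on $N$. Hoeffding's inequality given $\mathcal F$, together with (3.3), handles the last two conditions. The upper bound on $N$ then follows from $s\sum_i\xi_i\le|K|$.

Set $c_0=pc_1/2$ and
$$\rho(\eta)=\eta^{-1}n^{1/2}\,\mathbb P\big(\big||K|-n\big|\le\eta n\big).$$
Below, $\eta$ is small and $n$ is large in terms of $\eta$.

*A crude bound.* Take $s=\eta n/\Lambda$ and $y=(n/s)^{1/2}$. If $\eta$ is small in terms of $\delta$, then by (3.5) the event $\mathcal R\cap\{n\le|K|\le(1+c_0)n\}$ has probability at least $\delta n^{-1/2}/2$. On this event the attached sets $D_i$ contain at least $c_0n$ vertices. Detaching them one at a time, we reach a cluster whose size is within $\eta n$ of $n$.

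The event is therefore contained in the $\mathcal F$-measurable event that $N\le C/\eta$ and some value of $(\xi_i)$ gives $||K|-n|\le\eta n$. That value has conditional probability at least $e^{-C/\eta}$. Consequently, for $\eta$ small in terms of $\delta$,
$$\rho(\eta)\ge\exp(-\eta^{-3/2}). \tag{3.6}$$

*Shrinking the interval.* Now take $s=\eta^2n/\Lambda'$ and $1\le y\le c/\eta$. The event $\mathcal R\cap\{||K|-n|\le\eta n\}$ is contained in an $\mathcal F$-measurable event on which $N\asymp\eta^{-2}$ and $|n-\mu|\le Cy\eta Ns$. On the latter event, apply Lemma 3.3 conditionally on $\mathcal F$, with $x=n$, $z=Cy\eta$ and $H=\eta n$. Using (3.5), we obtain
$$\rho(\eta^2)\ge ce^{-Cy}\big(\rho(\eta)-C\eta^{-2}e^{-cy^2}\big). \tag{3.7}$$

Fix a small $\eta$ satisfying (3.6), and put $\eta_j=\eta^{2^j}$ and $y_j=2^{j/2}\eta^{-4/5}$. For $\eta$ small enough we have, for every $j\ge0$, that $y_j\le c/\eta_j$ and
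$$C\eta_j^{-2}e^{-cy_j^2}\le\tfrac12\exp(-2^j\eta^{-3/2}),\qquad \tfrac c2e^{-Cy_j}\ge\exp\big(-\tfrac12(3/2)^j\eta^{-3/2}\big).$$
Induction using (3.7) shows that, for each fixed $j$ and all large $n$,
$$\rho(\eta_j)\ge\exp\big(-(3/2)^j\eta^{-3/2}\big). \tag{3.8}$$
On the other hand, Theorem 2.2(i) with $k=1$ gives $\rho(\eta_j)\le3n^{3/2}u(n)+C\eta_j$. Since $\log(1/\eta_j)$ grows like $2^j$, we can fix $j$ so that $C\eta_j$ is at most half the right-hand side of (3.8). The lemma follows. ∎

*Proof of Theorem 2.2(ii).* Every $u(n)$ is positive, so we may take $n$ large. By (2.1),
$$\mathbb P(n\le|K|<4A^4n)\ge n^{-1/2}/(2A).$$
Let $I_i=[\zeta^in,\zeta^{i+1}n)$, where $\zeta=(1+c_0)^{1/2}$. For some $0\le i\le C$, we have $\mathbb P(|K|\in I_i)\ge cn^{-1/2}$.

If $i\ge1$, then $I_i\subset[j,(1+c_0)j]$ for every integer $j\in I_{i-1}$. Lemma 3.4 then gives $\mathbb P(|K|\in I_{i-1})\ge c'n^{-1/2}$. After boundedly many steps we reach $I_0$, and one more application of the lemma bounds $u(n)$. ∎

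### 3.3. Construction of the embedded sum

Mark each edge with probability $\varepsilon$, independently of everything else. A *block* is the vertex set of a component of the open unmarked edges. Blocks are thus the clusters of percolation with parameter $q=p(1-\varepsilon)$. Put
$$m_0=\alpha_0\varepsilon^{-2},\qquad m=\alpha\varepsilon^{-2},\qquad M=\beta\varepsilon^{-2}.$$
The constants $0<\alpha_0<\alpha<1<\beta$, and a positive integer $t$, will be chosen independently of $\varepsilon$.

A *link* is a marked edge joining two distinct blocks, each of size at least $m_0$. A *bud* is a component $D$ of the open edges that are not links, such that:

- $D\subset K\setminus\{o\}$ and $m\le|D|\le2M$;
- at most $t$ links leave $D$, and exactly one of them is open.

**Lemma 3.5.** *The constants can be chosen so that, for all sufficiently small $\varepsilon$ and all $n\ge m$,*
$$\mathbb P\big(|K|\ge n,\ \text{there are fewer than }c\varepsilon^2n\text{ buds}\big)\le C\varepsilon e^{-c\varepsilon^2n}.$$

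We first show that this suffices.

*Proof of Theorem 3.1.* Choose $\varepsilon$ so that $m=s$, and let $\Lambda=2\beta/\alpha$. Select each link independently with probability $1/2$. The links are determined by the marks and the states of unmarked edges. Hence, given the marks, the selection and the states of all unselected edges, the selected edges are independently open with probability $p$.

Call a component of the open unselected edges *pendant* if it avoids $o$, has size in $[m,2M]$, and has exactly one selected edge leaving it. Call this edge its *stem*. The stems are determined by the information just listed. Let $\mathcal F$ be generated by that information and the states of all edges other than stems. Given $\mathcal F$, the stems are still independently open with probability $p$.

Let $K_0$ be the cluster of $o$ when all stems are closed; it meets no pendant component. Let $D_1,\dots,D_N$ be the pendant components whose stems end in $K_0$, and let $\xi_i$ be the states of these stems. This gives the required representation of $K$.

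A bud is one of the $D_i$ if its open link is selected and the other links leaving it are not. Given all states and marks, this has probability at least $2^{-t}$. Among any $k$ buds we can find at least $k/(t+1)$ that share no link, and for these the events are independent. Thus $N\ge ck$ except with conditional probability $e^{-ck}$. Lemma 3.5 and the bound $\mathbb P(|K|\ge n)\le As^{-1/2}$ now give (3.2).

For $s=1$, declare every edge a link and use the same construction with single vertices as pendant components. Here $t=b$, and the buds are the vertices of $K\setminus\{o\}$ with exactly one open edge. To count them, explore $K$ depth first, one edge at a time. When a vertex other than $o$ is discovered, its previously examined edges are closed, except for the one just used. With conditional probability at least $(1-p)^b$ its remaining edges are closed too, and this is decided by the time of the next discovery. So the probability that $|K|\ge n$ and there are fewer than $cn$ buds is at most $Ce^{-cn}$. ∎

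It remains to prove Lemma 3.5. We will use two standard bounds. First, if the $Z_i\ge0$ are adapted and $\mathbb E(e^{Z_i}\mid\text{past})\le1+a$, then
$$\mathbb P(Z_1+\dots+Z_J\ge x)\le e^{aJ-x}. \tag{3.9}$$
Second, suppose that each experiment in a sequence succeeds with conditional probability at least $a$. Then
$$\mathbb P\big(k\text{ experiments occur and fewer than }ak/2\text{ of the first }k\text{ succeed}\big)\le e^{-ak/8}. \tag{3.10}$$

**The exploration.** We work on $R=\lceil1/\varepsilon\rceil$ independent disjoint copies of $G$; this will produce the factor $\varepsilon$ in Lemma 3.5. Let $K^*$ be the union of the clusters of the $R$ roots. The exploration maintains a union of blocks $U$, initially empty. Between steps, nothing is known about edges with both endpoints outside $U$. All choices are made according to a fixed ordering.

A *trial* at a vertex $v\notin U$ has two stages.

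1. Find the block $B$ of $v$. For edges touching $B$ but not $U$, reveal only whether they are both open and unmarked. Add $B$ to $U$.
2. Reveal the marks of these edges.

The marked edges from $B$ to the complement of the new $U$ become *ports*, with tail in $B$ and head outside. Ports are numbered in order of creation, and a port is *live* while its head is outside $U$. A trial *through* a live port is a trial at its head. The state of a marked edge stays hidden until we explicitly *examine* it.

We begin with trials at the $R$ roots and then repeat the following main step. Examine all marked edges with both endpoints in $U$, and make a trial through a live port whose tail is joined to a root by an open path in $U$. If there is no such port, stop; at that point $K^*\subset U$.

A trial through a port $e$ is a *hit* if the block containing the tail of $e$ has size at least $m_0$, and the block $B$ found satisfies $m\le|B|\le M$. After each hit, we suspend the main step and make an *attempt*, as follows. Let $U^\circ$ be the set $U$ just before the hit.

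1. Examine $e$, and abandon the attempt if it is closed.
2. Examine the marked edges with both endpoints in $U\setminus U^\circ$. Let $D$ be the set of vertices joined to $B$ by open paths in $U\setminus U^\circ$.
3. If no live port has its tail in $D$, the attempt is *completed*. Otherwise make a trial through such a port. Abandon the attempt if its first stage finds a block of size at least $m_0$ or makes $|U\setminus U^\circ|>2M$. If neither happens, return to step 2.

A trial that causes abandonment is still finished. If it is itself a hit, the next attempt starts at once. In all other cases, the main step resumes when an attempt ends. Every port used has its tail in $K^*$, so the exploration terminates almost surely.

The *back edges* of a completed attempt are the marked edges between $D$ and $U^\circ$. They are ports created before the hit. Apart from $e$, they are unexamined at the time of completion, and the next main step examines them. We observe that
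$$\text{if there are at most }t\text{ back edges and all but }e\text{ are closed, then }D\text{ is a bud.} \tag{3.11}$$
Indeed, $e$ is then a link and the only open edge leaving $D$. Moreover, $B$ is the only block of size at least $m_0$ in $U\setminus U^\circ$. So there is no link inside $D$, and every link leaving $D$ is a back edge.

**Estimates for trials.** Given the past, the block found in a trial is a $q$-percolation cluster in the complement of $U$. Its size is therefore stochastically dominated by $|K|$ under $\mathbb P_q$. By (2.1) and (3.1),
$$\mathbb P(|B|\ge x\mid\text{past})\le Ax^{-1/2},\qquad \mathbb E\big(e^{|B|\mathrm I[|B|<x]/x}\mid\text{past}\big)\le1+4Ax^{-1/2}. \tag{3.12}$$

Put $\chi=A/(p\varepsilon)$ and $\lambda=1/(4\chi^2)$. The tree-graph inequality of Aizenman and Newman [1] states that $\mathbb E_q|K|^j\le(2j-3)!!\,(\mathbb E_q|K|)^{2j-1}$. With (2.2), it gives
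$$\mathbb E_q\{|K|^2e^{\lambda|K|}\}\le\chi^3(1-2\lambda\chi^2)^{-3/2}\le3\chi^3.$$
Therefore
$$\mathbb E\big(e^{\lambda|B|\mathrm I[|B|>M]}\mid\text{past}\big)\le1+3\chi^3/M^2. \tag{3.13}$$

In the second stage, at most $b|B|$ edges can become ports. They do so independently, each with probability $\varepsilon/(1-q)\le\varepsilon/(1-p)$. Put $\kappa=2b/(1-p)$. Suppose that some trials are singled out by a rule using only the information available after their first stage. A Chernoff bound shows that, except with probability $e^{-c\varepsilon x}$,
$$\text{these trials create at most }\kappa\varepsilon x\text{ ports while their blocks have total size at most }x. \tag{3.14}$$
This also holds conditionally on the history through the first stage of the first such trial.

**Lemma 3.6.** *Fix $\alpha$ and $\beta$. For every sufficiently small $\alpha_0$ there is $a_0>0$ such that, for all sufficiently small $\varepsilon$, each attempt is completed with probability at least $a_0$, given the history through the first stage of its hit.*

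*Proof.* The edge $e$ is open with probability $p$; condition on this. Put $J'=\lfloor2\kappa\varepsilon M\rfloor$, so that $J'/\sqrt{m_0}\le2\kappa\beta/\sqrt{\alpha_0}$. Consider the first $J'$ trials of the attempt after the hit, or all of them if there are fewer.

By (3.12), for small $\varepsilon$ the probability that all their blocks are smaller than $m_0$ is at least
$$(1-Am_0^{-1/2})^{J'}\ge a_1:=\exp\big(-4A\kappa\beta/\sqrt{\alpha_0}\big).$$
By (3.9) and (3.12), the probability that their blocks smaller than $m_0$ have total size exceeding $M$ is at most
$$\exp\big(8A\kappa\beta/\sqrt{\alpha_0}-\beta/\alpha_0\big).$$
For small $\alpha_0$ this is at most $a_1/4$. Finally, apply (3.14) with $x=2M$ to these trials together with the hit. For small $\varepsilon$ its failure probability is at most $a_1/4$.

Thus, with probability at least $a_1/2$, these trials do not cause abandonment, and together with the hit they create at most $J'$ ports. Each trial uses a different one of those ports. The attempt is then completed within $J'$ trials, so we can take $a_0=pa_1/2$. ∎

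The next lemma controls how often new pieces touch the part already explored. It replaces the independence of branches on a tree.

**Lemma 3.7.** *Let $Y_J$ be the number of completed attempts having at least $t$ back edges among the first $J$ ports. Then*
$$\mathbb Ee^{Y_J}\le\exp\Big(\frac{3AJ}{t\sqrt m}\Big).$$

*Proof.* Let $v_j$ be the head of port $j$, and let $U_j$ be the set $U$ when that port is created. Say that port $j$ *touches* a set $W$ if $v_j\in W$ and $W\cap U_j=\emptyset$. Ports that are never created touch nothing. Define
$$X_j=\max_{\mathcal W}\sum_{W\in\mathcal W}\min\Big(1,\ \frac{\#\{i\le j:\text{ port }i\text{ touches }W\}}t\Big).$$
The maximum is over families of disjoint finite vertex sets, each of size at least $m$ and connected by the open edges inside it. We have $X_0=0$ and $0\le X_j-X_{j-1}\le1/t$. The sets $D$ of completed attempts form such a family, and each is touched by its back edges. Hence $Y_J\le X_J$.

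Suppose that port $j$ is created. Condition on the history at that time and on the states of all edges touching $U_j$, and write $\mathbb P'$ for the conditional law. The remaining edges are independently open with probability $p$, and $X_{j-1}$ is an increasing function of their states.

Suppose that $X_j>X_{j-1}$ and $X_j\ge z$. An optimal family for $X_j$ contains a set $W$ touched by port $j$. This set witnesses that the open cluster of $v_j$ outside $U_j$ has size at least $m$. The other sets of the family witness, using different edges, that $X_{j-1}\ge z-1$. The inequality of van den Berg and Kesten [4] bounds the probability that two increasing events have disjoint finite witnesses by the product of their probabilities. So
$$\mathbb P'(X_j>X_{j-1},\ X_j\ge z)\le Am^{-1/2}\,\mathbb P'(X_{j-1}\ge z-1).$$
Integrating against $e^z\,dz$ over $\mathbb R$ and removing the conditioning gives
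$$\mathbb E\{e^{X_j};\,X_j>X_{j-1}\}\le 3Am^{-1/2}\,\mathbb Ee^{X_{j-1}}.$$
Since $e^{X_j}-e^{X_{j-1}}\le t^{-1}e^{X_j}\mathrm I[X_j>X_{j-1}]$, it follows that
$$\mathbb Ee^{X_j}\le\Big(1+\frac{3A}{t\sqrt m}\Big)\mathbb Ee^{X_{j-1}}.$$
Iterating proves the lemma. ∎

*Proof of Lemma 3.5.* When $\varepsilon^2n$ is bounded, the claim follows from (2.1). We may therefore assume that $\varepsilon^2n$ exceeds any given constant. Call an event *negligible* if its probability is at most $Ce^{-c\varepsilon^2n}$. We work on $\{|K^*|\ge n\}$ and discard finitely many negligible events.

*Step 1: many blocks have size in $[m,M]$.* Let $\sigma$ be the index of the first trial after which $|U|\ge n$. By (3.14), we may assume that at most $\kappa\varepsilon n$ ports are created before that trial. Put $\kappa'=\kappa+2$ and $J=\lfloor\kappa'\varepsilon n\rfloor$. Every trial other than those at the roots uses a different port, so $\sigma\le R+\kappa\varepsilon n$, and hence $\sigma\le J$.

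Among the first $J$ trials, consider the total size of the blocks smaller than $m$, and that of the blocks larger than $M$. By (3.9), (3.12) and (3.13), these totals exceed $n/3$ with probabilities at most
$$\exp\Big\{\varepsilon^2n\Big(\frac{4A\kappa'}{\sqrt\alpha}-\frac1{3\alpha}\Big)\Big\}\qquad\text{and}\qquad\exp\Big\{\varepsilon^2n\Big(\frac{3\kappa'A^3}{p^3\beta^2}-\frac{p^2}{12A^2}\Big)\Big\},$$
respectively. Fix $\alpha$ small and $\beta$ large so that both events are negligible. With $\gamma=1/(6\beta)$, at least $n/(3M)=2\gamma\varepsilon^2n$ of the first $\sigma$ trials then find a block of size in $[m,M]$.

*Step 2: many of these trials are hits.* Call a trial *weak* if it is made at a root, or through a port whose tail lies in a block smaller than $m_0$. Whether a trial is weak is known before it is made. Fix $\delta>0$ with $4A\kappa\delta/\sqrt\alpha\le\gamma/2$.

The blocks smaller than $m_0$ in the first $J$ trials have total size exceeding $\delta n$ with probability at most
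$$\exp\Big\{\varepsilon^2n\Big(\frac{4A\kappa'}{\sqrt{\alpha_0}}-\frac\delta{\alpha_0}\Big)\Big\}.$$
Fix $\alpha_0$ so small that this event is negligible and Lemma 3.6 applies. By (3.14), we may then assume that the number of weak trials among the first $J$ is at most $R+\kappa\delta\varepsilon n\le2\kappa\delta\varepsilon n$.

Apply (3.9) to the indicators $\mathrm I[|B|\ge m]$ of the first $\lfloor2\kappa\delta\varepsilon n\rfloor$ weak trials, with $a=2Am^{-1/2}$. Their sum is at least $\gamma\varepsilon^2n$ with probability at most $e^{-\gamma\varepsilon^2n/2}$. So we may assume that at least $\gamma\varepsilon^2n$ of the first $\sigma$ trials are hits.

*Step 3: many hits give buds.* Put $\gamma'=a_0\gamma/4$. By Lemma 3.6 and (3.10), we may assume that at least $2\gamma'\varepsilon^2n$ of these hits lead to completed attempts. All their back edges are among the first $J$ ports. Lemma 3.7 gives
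$$\mathbb P(Y_J\ge\gamma'\varepsilon^2n)\le\exp\Big\{\varepsilon^2n\Big(\frac{3A\kappa'}{t\sqrt\alpha}-\gamma'\Big)\Big\}.$$
Fix $t$ so large that this event is negligible. Then at least $\gamma'\varepsilon^2n$ completed attempts have at most $t$ back edges. For each, the back edges other than $e$ are all closed with conditional probability at least $(1-p)^t$. By (3.10) and (3.11),
$$\mathbb P\big(|K^*|\ge n,\ \text{the }R\text{ copies contain fewer than }c\varepsilon^2n\text{ buds in total}\big)\le Ce^{-c\varepsilon^2n}. \tag{3.15}$$

*Step 4: return to one copy.* Let $\pi_0$ be the probability in Lemma 3.5, with the threshold from (3.15). Let $E_i$ be the event that copy $i$ has the property in that lemma, while every other root cluster has size less than $m$. These other clusters contain no buds, so $E_i$ is contained in the event in (3.15). The $E_i$ are disjoint, and for small $\varepsilon$,
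$$\mathbb P(E_i)\ge\pi_0(1-Am^{-1/2})^{R}\ge c\pi_0.$$
Thus $cR\pi_0\le Ce^{-c\varepsilon^2n}$, as required. ∎

This completes the proofs of Theorems 3.1 and 2.2.

## 4. Applications

In each application we first record the known input and then apply Corollary 2.3. The *spread-out lattice* of range $L$ has vertex set $\mathbb Z^d$ and an edge between $x$ and $y$ whenever $0<\|x-y\|_\infty\le L$.

### 4.1. Graphs satisfying the triangle condition

Let $\tau(x,y)$ be the probability that $x$ and $y$ are connected at criticality. The triangle condition is
$$\sum_{x,y}\tau(o,x)\tau(x,y)\tau(y,o)<\infty.$$

**Theorem 4.1** (Aizenman and Newman [1], Barsky and Aizenman [2]; see Hutchcroft [17] for this generality). *An infinite locally finite Cayley graph satisfying the triangle condition satisfies (2.1) and (2.2).*

The condition is known in the following cases, among others:

- nearest-neighbour $\mathbb Z^d$ with $d\ge11$ (Fitzner and van der Hofstad [9]);
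- spread-out lattices with $d>6$ and $L$ sufficiently large (Hara and Slade [11]);
- nonamenable hyperbolic Cayley graphs, and products of $\mathbb Z^d$ with a regular tree of degree at least three (Hutchcroft [15, 16]).

**Theorem 4.2.** *On every graph as in Theorem 4.1, and in particular in all the cases just listed, there are $c,C>0$ such that*
$$cn^{-3/2}\le\mathbb P_{p_c}(|K|=n)\le Cn^{-3/2}\qquad\text{for all }n\ge1.$$

*Proof.* Combine Theorem 4.1 and Corollary 2.3(i). ∎

### 4.2. Spread-out percolation above six dimensions

**Theorem 4.3** (Hara and Slade [13], Theorem 1.1 at zero frequency). *On the spread-out lattice with $d>6$ and $L$ sufficiently large, there is $a'>0$ such that*
$$\mathbb E\{|K|e^{-h|K|}\}\sim a'h^{-1/2}\qquad\text{as }h\downarrow0.$$

**Theorem 4.4.** *Under the same assumptions,*
$$\mathbb P_{p_c}(|K|=n)\sim\frac{a'}{\sqrt\pi}\,n^{-3/2},\qquad \frac{\mathbb P_{p_c}(|K|=n+1)}{\mathbb P_{p_c}(|K|=n)}=1-\frac3{2n}+o(1/n).$$
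*In particular, the point probabilities are eventually strictly decreasing.*

*Proof.* Karamata's Tauberian theorem gives $\mathbb E\{|K|;|K|\le n\}\sim2a'\sqrt{n/\pi}$. Summation by parts then gives $\mathbb P(|K|\ge n)\sim2a'/\sqrt{\pi n}$. The lattice is mean-field by Section 4.1, so Corollary 2.3(ii) applies. ∎

### 4.3. Clusters of a prescribed size

For a lattice with vertex set $\mathbb Z^d$ and a constant $w>0$, define the random probability measure
$$\Xi=\frac1{|K|}\sum_{x\in K}\delta_{x/(w|K|^{1/4})}.$$
Hara and Slade [12] conjectured that, for $d>6$ and suitable $w$, the law of $\Xi$ given $|K|=n$ converges to that of integrated super-Brownian excursion $\mathcal I$. In [14] they proved convergence of the first two moment measures for the nearest-neighbour model in sufficiently large dimension.

Convergence of the cluster to super-Brownian motion under its canonical measure gives an averaged form of this statement:
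$$\text{under }\mathbb P(\,\cdot\mid|K|\ge n),\qquad (|K|/n,\ \Xi)\Longrightarrow(Y,\mathcal I), \tag{4.1}$$
where $Y$ is independent of $\mathcal I$ and $\mathbb P(Y>y)=y^{-1/2}$ for $y\ge1$. Blanc-Renaudie and Hutchcroft [6] establish the super-Brownian limit for the nearest-neighbour model in high dimension and for sufficiently spread-out models with $d>6$. We take (4.1) as a hypothesis and remove the averaging.

**Theorem 4.5.** *If the lattice is mean-field and (4.1) holds, then $\Xi\Longrightarrow\mathcal I$ under $\mathbb P(\,\cdot\mid|K|=n)$.*

*Proof.* Let $\varphi_1,\dots,\varphi_r:\mathbb R^d\to[-1,1]$ be continuous with compact support, and put
$$F(j)=\mathbb E\Big(\prod_{i=1}^r\Xi(\varphi_i)\ \Big|\ |K|=j\Big)=\int\prod_{i=1}^r\varphi_i\Big(\frac{x_i}{wj^{1/4}}\Big)\,d\mu_j^r(x).$$
For $n\le j\le(1+\eta)n$, Corollary 2.3(iii) gives $d_{\mathrm{TV}}(\mu_j^r,\mu_n^r)\le C\eta$. Replacing $j^{1/4}$ by $n^{1/4}$ changes the integrand by an amount that tends to zero with $\eta$, uniformly in $x$ and $n$. Hence $|F(j)-F(n)|\le\omega(\eta)$, where $\omega(\eta)\to0$ as $\eta\to0$.

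By (4.1), the average of $F(j)$ over this range of $j$, weighted by $u(j)$, converges to $\mathbb E\prod_i\mathcal I(\varphi_i)$. Letting $\eta\to0$ shows that $F(n)$ has the same limit. These joint moments of bounded variables give convergence in law for the vague topology. Since $\Xi$ and $\mathcal I$ are probability measures, the convergence also holds for the weak topology. ∎
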